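\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\z}{\mathbb Z}
\newcommand{\F}{\mathbb F_p}
\newcommand{\St}{\mathcal P^1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Free actions on products of spheres]{Free Actions of $(\z/p)^r$ on Products of Spheres of Unequal Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that if $(\z/p)^r$ acts freely on a product of $k$ spheres whose dimensions are congruent to $1$ modulo $2p$, then $r\le k$. More generally, this rank conjecture holds for odd-dimensional spheres $S^{n_i}$ whenever $p\nmid n_i+1$ and the dimensions satisfy a separation condition. There is no bound on the number of spheres or on the ratios of their dimensions, and no assumption on the action on homology.
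\end{abstract}

\maketitle

\section{Introduction}

The theory of free actions on a manifold has two parts: deciding which groups act, and classifying the actions. For products of spheres the second part has been carried out in a few cases, such as the free involutions on $S^2\times S^3$ classified by Su \cite{Su}. The first part is open even for abelian groups. The \emph{rank conjecture}, which goes back to Conner \cite{Conner}, asserts that
\[
r\le k \quad\text{if $(\z/p)^r$ acts freely on } S^{n_1}\times\dots\times S^{n_k}.
\]
It is one of the five conjectures singled out in the survey of Adem and Davis \cite{AD}.

The case $k=1$ is due to Smith and the case $k=2$ to Heller \cite{Heller}. For $p=2$ the conjecture was recently proved by VandeBogert \cite{VdB}. For odd $p$ it is known for spheres of equal dimension, by Carlsson \cite{Carlsson} and Adem and Browder \cite{AB}. Okutan and Yal\c{c}\i n \cite{OY} proved it for homologically trivial actions when the dimensions are large compared with their differences. Hanke \cite{Hanke} proved it when $p$ exceeds three times the dimension of the product. An inequality of VandeBogert and Walker, announced in \cite{VdB}, gives $r\le (p-1)k/\log_2p$ in general. In this paper we obtain the sharp bound at every odd prime, for a class of products with arbitrarily many spheres of widely different dimensions.

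\smallskip

Two examples explain the setting. First, $(\z/p)^k$ acts freely on any product of $k$ odd-dimensional spheres, one factor on each sphere, so the conjectured bound is attained. In this example, as for homologically trivial actions on spheres of equal dimension, the $k$ generators of the cohomology transgress to $k$ classes in the cohomology of the group. One then studies the common zeros of these classes. Second, for $S^7\times S^{13}\times S^{25}$ the Serre spectral sequence of an action has room for a differential $x_{25}\mapsto a\,x_7x_{13}$. The generators need not be transgressive, and the $k$ equations are not available. This is the difficulty that has to be overcome.

\begin{theorem}\label{thm:main}
Let $p$ be an odd prime and let $n_1,\dots,n_k$ be odd positive integers such that
\begin{enumerate}
\item no $n_i+1$ is divisible by $p$;
\item any two distinct elements of the set
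\[
D=\{0\}\cup\{p^e(n_i-1) : 1\le i\le k,\ e\ge 0\}
\]
differ by at least $2p$.
\end{enumerate}
If $G=(\z/p)^r$ and $X$ is a finite-dimensional free $G$-CW complex homotopy equivalent to $S^{n_1}\times\dots\times S^{n_k}$, then $r\le k$.
\end{theorem}

Repeated dimensions are allowed. The proof also applies to free topological actions on the product itself. Both conditions hold if every $n_i-1$ is divisible by $2p$, which gives the following.

\begin{corollary}
Let $p$ be an odd prime and suppose $n_i\equiv 1 \pmod{2p}$ for all $i$. Then $(\z/p)^r$ acts freely on $S^{n_1}\times\dots\times S^{n_k}$ if and only if $r\le k$.
\end{corollary}

\begin{remark}
For $p=3$ the corollary covers every product of spheres of dimensions $1,7,13,19,\dots$. For fixed $p$ and $k$, condition (2) holds for a set of odd $k$-tuples of density one. We do not prove the conjecture for dimensions violating (1) or (2), or when even-dimensional spheres occur.
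\end{remark}

\begin{remark}
Instead of $k$ equations of large degree, we construct one polynomial function on $G$, of degree at most $k(p-1)$, which vanishes everywhere except at the origin. (Assume here that the action on homology is trivial.) It is the determinant of the Steenrod operation $\St$ on the cohomology of $\Omega X$, shifted by the weights $(n_i+1)/2$. Its definition uses only the $(2p-1)$-skeleton of $BG$, and its vanishing is checked on one cyclic subgroup at a time.

Combining Steenrod operations with the existence of zeros of polynomials goes back to Carlsson \cite{Carlsson80}. Condition (1) appears in the work of Lewis \cite{Lewis} on $S^n\times S^n$. The obstruction class of \S 3 serves the purpose that pure Sullivan models serve in the work of Allday and Halperin \cite{AH} and in \cite{Hanke}.
\end{remark}

In \S 2 we construct the matrix of $\St$. In \S 3 we attach an obstruction class to a free action of $\z/p$ and show that it is an eigenvector of this matrix; this is the main step. The theorem is deduced in \S 4.

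\section{Preliminaries}

In \S 2 and \S 3 we keep the hypotheses of Theorem \ref{thm:main} and assume in addition that all $n_i>1$. By condition (2), $n_i\ge 2p+1$, so $X$ is $2p$-connected. Coefficients are $\F$ unless indicated, and $X_{hG}\to BG$ denotes the Borel construction.

\subsection{Homology of the loop space}
We have $H_*(\Omega X;\z)=\z[y_1,\dots,y_k]$, with $y_i$ primitive of degree $n_i-1$. Since $X$ is simply connected, $G$ acts on this ring. Let $L\cong\z^k$ be its lattice of indecomposables and let $G_0\subset G$ be the kernel of the action on $L$. An element of $G_0$ acts on each $H_j(\Omega X;\z)$ by a unipotent automorphism of finite order. Hence $G_0$ acts trivially on $H_*(\Omega X;\z)$.

Put $U=H_*(\Omega X)$ and $V=L/p$, and let $P\subset U$ be the space of primitives. The elements $y_i^{p^e}$ form a basis of $P$. The natural map $P\to V$ is an equivariant surjection with kernel $\{u^p: u\in P\}$. In the dual Hopf algebra $U^*$, the space of indecomposables is $P^*$ and the space of primitives is $V^*$. All these spaces are concentrated in degrees belonging to $D$.

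The following is a weak form of an estimate of Adem and Browder \cite{AB}.

\begin{lemma}\label{lem:lattice}
If an elementary abelian $p$-group $E$ acts faithfully on a lattice $A$, then
\[
\rk E+\dim (A/p)^E\le \rk A.
\]
\end{lemma}
\begin{proof}
Suppose $E\ne1$. A nontrivial irreducible summand of $A\otimes\mathbb Q$ has a kernel $E'$ of index $p$, so $E$ acts nontrivially on $A^{E'}$. As $p$ is odd, Minkowski's lemma shows that $E$ acts nontrivially on $A^{E'}/p$, which is a subspace of $(A/p)^{E'}$. Thus $\dim(A/p)^{E}<\dim (A/p)^{E'}$, and the lemma follows by induction on $\rk E$.
\end{proof}

\subsection{The fibrewise loop space}
Let $B_0$ be the $(2p-1)$-skeleton of a model of $BG_0$ of finite type, and put $\Lambda=H^*(B_0)$. Since $X$ is $2p$-connected, the fibration $X_{hG_0}\to BG_0$ has a section $\sigma$ over $B_0$. Let $\cL_0\to B_0$ be the fibrewise loop space based at $\sigma$. We regard $B_0$ as the subspace of constant loops.

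\begin{lemma}\label{lem:collapse}
The Serre spectral sequence of $\cL_0\to B_0$ collapses. Hence $H^*(\cL_0)\cong\Lambda\otimes U^*$ as a $\Lambda$-module.
\end{lemma}
\begin{proof}
We have $E_2=\Lambda\otimes U^*$. Suppose that $d_\ell$ is the first nonzero differential, so that $2\le \ell\le 2p-1$. Choose $\xi\in U^*$ of least degree with $d_\ell\xi\neq0$. Since $d_\ell$ is a derivation, $\xi$ is indecomposable. Naturality for the loop multiplication $\cL_0\times_{B_0}\cL_0\to\cL_0$ and the minimality of $\xi$ show that $d_\ell\xi$ is primitive, that is, $d_\ell\xi\in\Lambda^\ell\otimes V^*$. Therefore $\ell-1$ is a difference of two elements of $D$, contrary to condition (2).
\end{proof}

Let $I=H^*(\cL_0,B_0)$, an ideal of $H^*(\cL_0)$. For each $j$ choose a linear map $P_j^*\to H^j(\cL_0,B_0)$, $\lambda\mapsto\xi_\lambda$, such that the restriction of $\xi_\lambda$ to the fibre agrees with $\lambda$ on $P_j$. By Lemma \ref{lem:collapse} such maps exist, and the $\xi_\lambda$ generate $I/I^2$ as a $\Lambda$-module. We extend $\lambda\mapsto\xi_\lambda$ linearly over $\Lambda$.

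\subsection{The matrix of $\St$}
Let $\lambda\in P_j^*$. Modulo $I^2$, the class $\St\xi_\lambda$ is a $\Lambda$-linear combination of classes $\xi_\mu$ whose degrees lie between $j-1$ and $j+2p-2$. By condition (2) these degrees all equal $j$. So there is an element $b_j\in\Lambda^{2p-2}\otimes\End(P_j)$ with
\begin{equation}\label{eq:b}
\St\xi_\lambda\equiv \xi_{\lambda\circ b_j} \pmod{I^2}\qquad(\lambda\in P_j^*).
\end{equation}

Let $C=\z/p$ and fix a generator $t\in H^2(BC)$. For $g\in G_0$ let $i_g\colon C\to G_0$ send $1$ to $g$. Since $\Lambda^{2p-2}=H^{2p-2}(BG_0)$, we can define $b_j(g)\in\End(P_j)$ by
\[
i_g^*b_j=t^{p-1}\,b_j(g).
\]

\begin{lemma}\label{lem:b}
\
\begin{enumerate}
\item The entries of $b_j(g)$ are homogeneous polynomials of degree $p-1$ in $g\in G_0$.
\item If $u\in P$ and $u^p$ has degree $j$, then $b_j(g)u^p=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The ring $H^*(BG_0)$ is the tensor product of an exterior algebra on classes of degree $1$ and a polynomial algebra on their Bocksteins. The map $i_g^*$ kills every monomial of even degree containing exterior classes. It sends each polynomial generator to $t$ times a linear function of $g$.

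(2) Let $\mathcal H$ be the even-degree part of the graded module $\Hom_\Lambda(H^*(\cL_0),\Lambda)$. Loop multiplication makes $\mathcal H$ an associative algebra, and
\[
(\St z)(\xi)=\St(z(\xi))-z(\St\xi)
\]
defines a derivation of it. Say that $z$ has filtration $\ge a$ if its values lie in $\Lambda^{\ge a}$. The associated graded algebra is $\Lambda^{\rm even}\otimes U$, which is commutative. Thus taking a commutator raises the total filtration by at least $2$. Elements of filtration $\ge 2p$ vanish. The same holds for the algebra $\mathcal H^{(2)}$ attached to $\cL_0\times_{B_0}\cL_0$, and the diagonal gives an algebra map $\Delta\colon\mathcal H\to\mathcal H^{(2)}$.

Lift $u$ to $z\in\mathcal H$. The image of $\St z$ in $U$ is primitive of degree $|u|-2p+2$, and is therefore zero by condition (2) of the theorem. So $\St z$ has filtration $\ge2$, and
\[
\St(z^p)=(\ad z)^{p-1}(\St z)
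\]
has filtration $\ge 2p$. Hence $\St(z^p)=0$.

Similarly $\Delta z=z\otimes1+1\otimes z+\varepsilon$, with $\varepsilon$ of filtration $\ge2$. By Jacobson's formula, $\Delta(z^p)-z^p\otimes 1-1\otimes z^p$ is a linear combination of $\varepsilon^p$ and of Lie monomials of length $p$ containing $\varepsilon$. All of these have filtration $\ge2p$. So $z^p$ is primitive, and it vanishes on $I^2$.

Finally, $z^p(\xi_\lambda)=\lambda(u^p)$ is a scalar for $\lambda\in P_j^*$. By \eqref{eq:b},
\[
0=(\St z^p)(\xi_\lambda)=-z^p(\St\xi_\lambda)=-\lambda(b_ju^p).\qedhere
\]
\end{proof}

In particular $b_j(g)$ induces an endomorphism $\bar b_j(g)$ of $V_j$, whose entries are again homogeneous polynomials of degree $p-1$ in $g$.

\section{Linearized Base Points and Obstruction Classes}

Fix a nontrivial element $g\in G_0$ and let $C$ act on $X$ through $i_g$. Let $B\subset BC$ be the standard $(2p-1)$-skeleton, a lens space. We take $BC\to BG_0$ to be cellular and pull back $\sigma$, $\cL_0$ and the classes $\xi_\lambda$ to $B$. The pullback of $\cL_0$ is denoted by $\cL$.

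\subsection{Linearized base points}
The obstructions to a section of $X_{hC}\to BC$ involve all the homotopy groups of spheres. We replace $X$ by a space whose homotopy groups are the homology groups of $\Omega X$.

Let $R=H\z_{(p)}$ be the Eilenberg--Mac\,Lane spectrum. By a local system we mean a local system of $R$-module spectra in the $\infty$-categorical sense. A point $x\in X$ represents a local system $M_x$ on $X$, whose stalk at $x'$ is the smash product of $R$ with the space of paths from $x'$ to $x$, with a disjoint base point. We have
\[
\colim_X M_x\simeq R,\qquad \End(M_x)\simeq R\wedge(\Omega_xX)_+ .
\]
Let $F=F(X)$ be the space of pairs $(M,\epsilon)$, where $M$ is a local system on $X$ and $\epsilon\colon\colim M\to R$ is an equivalence, which are equivalent to some $M_x$ with its canonical $\epsilon$. This connected space is functorial in $X$, without a choice of base point, and $x\mapsto M_x$ is a natural map $X\to F$.

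A loop in $F$ at $M_x$ is an endomorphism $\phi$ of $M_x$ of augmentation $1$. Such an endomorphism is invertible because $\Omega X$ is connected. Hence $\phi\mapsto\phi-1$ gives
\begin{equation}\label{eq:loop}
\Omega F\simeq\Omega^\infty(R\wedge\Omega X),\qquad \pi_{j+1}F=\widetilde H_j(\Omega X;\z_{(p)}).
\end{equation}
Thus $F$ is $2p$-connected. Its homotopy groups are torsion free, lie in odd degrees, and carry the trivial action of $C$.

Put $T=F_{hC}$, and let $T_{<n}\to BC$ be the fibrewise Postnikov stage retaining the homotopy groups of $F$ in degrees less than $n$.

\begin{lemma}\label{lem:section}
A section of $T_{<n}\to BC$ is unique up to homotopy if it exists. For large $n$ there is no section.
\end{lemma}
\begin{proof}
The obstructions to uniqueness lie in the groups $H^j(C;\pi_jF)$. These vanish because $H^{\rm odd}(C;\z_{(p)})=0$.

If every stage had a section, these sections would be compatible up to homotopy, and $T$ would have a section. This is a local system $M$ on $X_{hC}$ such that $\pi_!M$ is the constant system $R$, where $\pi\colon X_{hC}\to BC$ is the projection. Let $\tilde t$ generate $H^2(BC;\z_{(p)})$. Multiplication by $\tilde t^N$ on $\pi_!M$ is induced by multiplication by $\pi^*\tilde t^N$ on $M$. The latter class is zero for large $N$, since $X_{hC}\simeq X/C$ is finite-dimensional. So $\tilde t^N=0$, which is false.
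\end{proof}

Let $n$ be the largest integer for which $T_{<n}$ has a section $s$. Then $n=2m-1$ is odd and $n\ge 2p+1$. The obstruction to lifting $s$ is a nonzero class in $H^{2m}(C;\pi_nF)$. Reduction modulo $p$ is injective on this group, and we write the reduced class as
\[
t^m\,W,\qquad 0\neq W\in U_{n-1}.
\]
Every element of $G$ is a $C$-equivariant self-map of $X$, and it preserves $s$ by uniqueness. Hence $W$ is invariant under all of $G$.

\subsection{Transgression}
Let $Z\to BC$ be any fibration with $(n-1)$-connected fibre, with a given section over $B$. Write $Z_B$ for its restriction to $B$ and $\cN\to B$ for the fibrewise loop space of $Z_B$. For $j\le n+2p-3$ define
\[
\tau\colon H^j(\cN,B)\cong H^{j+1}(Z_B,B)\cong H^{j+2}(B,Z_B)\cong H^{j+2}(BC,Z)\to H^{j+2}(BC).
\]
The first isomorphism is the cohomology suspension, which is bijective because $j+1\le 2n-2$. The second comes from the section. The third is restriction. It is bijective because $BC$ is obtained from $B$ by attaching cells of dimension at least $2p$, and these contribute only in degrees at least $n+2p+1$.

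The map $\tau$ is natural in $Z$. It commutes with $\St$ and with multiplication by $t$, within the stated range. A class $\kappa\in H^{j+1}(Z)$ has a suspension $\Omega\kappa\in H^j(\cN,B)$, whose image in $H^{j+2}(BC,Z)$ is the coboundary of $\kappa$. Therefore
\begin{equation}\label{eq:global}
\tau(\Omega\kappa)=0\qquad\text{for all }\kappa\in H^{j+1}(Z).
\end{equation}

We apply this to the homotopy pullback $Z=BC\times_{T_{<n}}T$, formed with $s$. Its fibre is the $(n-1)$-connected cover of $F$. Since $F$ is $2p$-connected and $\dim B=2p-1$, the space of sections of $T_{<n}$ over $B$ is simply connected. So there is a unique homotopy class of paths from the section $M_\sigma$ to $s|_B$. This lifts $M_\sigma$ to a section of $Z_B$.

By \eqref{eq:loop}, $\cN$ is the fibrewise $(n-2)$-connected cover of $\Omega^\infty(R\wedge\cL)$. A class $\xi\in H^j(\cL,B)$ is a fibrewise $R$-linear map $R\wedge\cL\to\Sigma^jH\F$. Equivalently, it is a linear functional on $\End(M_\sigma)$ vanishing on $1$. Let $\hat\xi\in H^j(\cN,B)$ be the class $\phi\mapsto\xi(\phi)$, and put
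\[
\omega(\xi)=\tau(\hat\xi)\in H^{j+2}(BC)\qquad (j\le n+2p-3).
\]
Then $\omega$ commutes with multiplication by $t$. In degree $n-1$, the map $\tau$ is the transgression of the fundamental classes of the fibre, which is given by the obstruction class. Choosing the sign of $W$ suitably, we have
\begin{equation}\label{eq:W}
\omega(\xi)=\langle\xi|_{\Omega X},W\rangle\, t^m\qquad\text{if } |\xi|=n-1 .
\end{equation}

\subsection{Products and the Steenrod operation}
The assignment $\xi\mapsto\hat\xi$ preserves neither products nor Steenrod operations. We show that in both cases the error is killed by $\tau$.

\begin{lemma}\label{lem:product}
If $\xi,\xi'\in H^*(\cL,B)$ and $|\xi|+|\xi'|\le n+2p-3$, then $\omega(\xi\xi')=0$.
\end{lemma}
\begin{proof}
There are two $C$-equivariant maps $\alpha,\beta\colon F(X)\to F(X\times X)$, given by
\[
\alpha(M)=\Delta_!M,\qquad\beta(M)=M\boxtimes M.
\]
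Both send $M_x$ to $M_{(x,x)}$, naturally in $x$. The uniqueness assertion of Lemma \ref{lem:section} holds for $X\times X$ as well. So $\alpha s$ and $\beta s$ are homotopic to one section $s'$. Let $Z'$, $\cN'$ and $\tau'$ be formed from $X\times X$ and $s'$, with the same $n$.

We obtain maps $\alpha,\beta\colon Z\to Z'$ over $BC$. They preserve the sections over $B$, because the paths used to define these sections are unique up to homotopy. The induced maps $\cN\to\cN'$ cover $\phi\mapsto\Delta_*\phi$ and $\phi\mapsto\phi\otimes\phi$ respectively. For $\zeta=\xi\times\xi'\in H^*(\cL\times_B\cL,B)$ this gives
\[
\alpha^*\hat\zeta=\widehat{\xi\xi'},\qquad \beta^*\hat\zeta=\hat\xi\,\hat\xi'.
\]
The groups $H^*(\cN,B)$ vanish below degree $n-1$, and $n+2p-3<2n-2$. Hence $\hat\xi\hat\xi'=0$, and naturality gives
\[
\omega(\xi\xi')=\tau(\alpha^*\hat\zeta)=\tau'(\hat\zeta)=\tau(\beta^*\hat\zeta)=0.\qedhere
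\]
\end{proof}

\begin{lemma}\label{lem:steenrod}
If $\xi\in H^{n-1}(\cL,B)$, then $\omega(\St\xi)=\St\omega(\xi)$.
\end{lemma}
\begin{proof}
Let $\iota\in H^0(R)$ be the fundamental class. Then $\hat\xi$ comes from the stable class $\iota\wedge\xi$ on $R\wedge\cL$. By the Cartan formula,
\[
\St\hat\xi=\widehat{\St\xi}+\theta,
\]
where $\theta\in H^{n+2p-3}(\cN,B)$ comes from $\St\iota\wedge\xi$. By \eqref{eq:global} it suffices to show that $\theta$ is the suspension of a class on $Z$. We construct this class from the first obstruction to lifting a local system to the sphere spectrum.

\smallskip\noindent\emph{Step 1: a twisted class on $T$.}
Each stage in the Postnikov tower of a connective $E_\infty$-ring is a square-zero extension of the previous one \cite[Corollary 7.4.1.28]{Lurie}. For the $p$-local sphere, the first nontrivial stage is thus classified by a map of $E_\infty$-rings over $R$
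\[
\eta=(1,\delta)\colon R\to R'=R\oplus\Sigma^{2p-2}H\F .
\]
Here $R'$ is the trivial square-zero extension. The component $\delta$ is the first $k$-invariant of the $p$-local sphere, a nonzero multiple of $\St\iota$.

For $(M,\epsilon)\in F$, let $M'$ be the base change of $M$ along $\eta$. Regard $M'$ as an $R$-module through the other map $(1,0)\colon R\to R'$. There is a natural cofibre sequence of local systems
\[
\Sigma^{2p-2}M/p\longrightarrow M'\longrightarrow M\xrightarrow{\ \kappa(M)\ }\Sigma^{2p-1}M/p .
\]
Let $\mathcal E$ be the local system on $T$ with stalks $\End(M)$. By naturality $\kappa$ is a section of $\Sigma^{2p-1}\mathcal E/p$ over $T$.

Since $M_x$ is induced from the sphere spectrum, the sequence splits canonically for $M=M_x$. An automorphism $\phi$ of $M_x$ induces the automorphism $\eta(\phi)$ of $M'_x$. With respect to the splitting this is triangular, with diagonal entries $\phi$ and off-diagonal entry $(\delta\wedge1)(\phi)$. Hence the map induced by $\kappa$ on loops at $M_x$ is, up to sign,
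\begin{equation}\label{eq:kappa}
\phi\longmapsto(\delta\wedge1)(\phi)\cdot\phi^{-1}.
\end{equation}

\smallskip\noindent\emph{Step 2: extension of $\xi$.}
The augmentation splits $\mathcal E$ as $R\oplus\mathcal I$, where the homotopy groups of $\mathcal I$ are $\widetilde H_*(\Omega X;\z_{(p)})$. Those of the truncation $\mathcal I_{\le n-1}$ lie in degrees $2p,\dots,n-1$. So the space classifying this local system has no homotopy above degree $n-2p$. As $Z\to BC$ is $n$-connected, the restriction of $\mathcal I_{\le n-1}$ to $Z$ is pulled back from a local system on $BC$.

The latter system is a sum of shifts of the constant system $R$, because $H^{\rm odd}(C;\z_{(p)})=0$ forces all its $k$-invariants to vanish. Since $H^*(BC)\to H^*(B)$ is onto, every $R$-linear map from it to $\Sigma^{n-1}H\F$ over $B$ extends over $BC$. Thus $\xi$ extends to an $R$-linear map
\[
\tilde\xi\colon\mathcal E|_Z\to\Sigma^{n-1}H\F ,
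\]
and hence to an $H\F$-linear map on $\mathcal E/p$.

\smallskip\noindent\emph{Step 3: the suspension.}
Consider $\tilde\xi(\kappa)\in H^{n+2p-2}(Z)$. By \eqref{eq:kappa} its suspension is, up to sign,
\[
\phi\longmapsto \xi\big((\delta\wedge1)(\phi)\big)+\xi\big((\delta\wedge1)(\phi)\cdot(\phi^{-1}-1)\big).
\]
The first term is a nonzero multiple of $\theta$. The second factors through the reduced diagonal $\cN\to\cN\wedge_B\cN$. It vanishes, because the cohomology of $(\cN\wedge_B\cN,B)$ is zero below degree $2n-2$. So $\theta$ is a suspension, as required.
\end{proof}

The outcome of this section is the following.

\begin{proposition}\label{prop:eigen}
For every nontrivial $g\in G_0$ there are an index $i$ and a nonzero $G$-invariant vector $w\in V_{n_i-1}$ such that
\[
\bar b_{n_i-1}(g)\,w=\frac{n_i+1}{2}\,w .
\]
\end{proposition}
\begin{proof}
Every class of $U^*$ extends to $\cL$. So by \eqref{eq:W} and Lemma \ref{lem:product}, $W$ annihilates the decomposables of $U^*$, that is, $W\in P_{n-1}$.

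Let $\lambda\in P_{n-1}^*$. By \eqref{eq:W},
\[
\St\omega(\xi_\lambda)=\lambda(W)\,\St(t^m)=m\,\lambda(W)\,t^{m+p-1}.
\]
By \eqref{eq:b}, Lemma \ref{lem:product} and \eqref{eq:W},
\[
\omega(\St\xi_\lambda)=\lambda\big(b_{n-1}(g)W\big)\,t^{m+p-1}.
\]
These are equal by Lemma \ref{lem:steenrod}, so $b_{n-1}(g)W=mW$.

Suppose that $W=u^p$ with $u\in P$. Then $p$ divides $n-1=2(m-1)$, so $m\equiv1\pmod p$. Lemma \ref{lem:b}(2) now gives $W=b_{n-1}(g)W=0$, a contradiction. Hence the image $w$ of $W$ in $V_{n-1}$ is nonzero. In particular $n=n_i$ for some $i$, and $w$ has the stated properties.
\end{proof}

\section{Proof of the theorem}

It remains to form the determinant and to remove the assumption that there are no circle factors.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume first that all $n_i>1$. For each degree $j$ with $V_j\neq0$, choose a linear projection $\rho_j\colon V_j\to V_j^G$. Define
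\[
f(g)=\prod_j\det\Big(\frac{j+2}{2}-\rho_j\,\bar b_j(g)\ \Big|\ V_j^G\Big)\in\F\qquad(g\in G_0).
\]
By Lemma \ref{lem:b}, $f$ is a polynomial of degree at most $(p-1)\dim V^G$ on the vector space $G_0$. Its value at the origin is a product of numbers $(n_i+1)/2$, which is nonzero by condition (1). By Proposition \ref{prop:eigen} it vanishes at every other point. Thus
\[
\sum_{g\in G_0}f(g)\neq0 .
\]
On the other hand, a polynomial on $\F^{\,a}$ of degree less than $(p-1)a$ has sum zero. Indeed, each of its monomials has some exponent $e<p-1$, and $\sum_{x\in\F}x^e=0$; this is the argument of Chevalley and Warning. Therefore $\rk G_0\le\dim V^G$. Since $G/G_0$ acts faithfully on $L$, Lemma \ref{lem:lattice} gives
\[
r=\rk G_0+\rk(G/G_0)\le\dim V^G+\rk(G/G_0)\le k .
\]

\medskip

Now suppose that $X\simeq (S^1)^a\times X'$, where $X'$ is the product of the remaining $k-a$ spheres. The group $\Gamma=\pi_1(X/G)$ is an extension of $G$ by $A=\z^a$. Let $G_1\subset G$ be the kernel of the action on $A$, and let $\Gamma_1$ be its preimage in $\Gamma$. The commutator pairing $G_1\times G_1\to A$ is bilinear, hence zero, so $\Gamma_1$ is abelian.

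Taking $p$-th powers of lifts defines a homomorphism $G_1\to A/p$. It commutes with conjugation by $\Gamma$, so its image lies in $(A/p)^G$. Its kernel $G_2$ is isomorphic to the torsion subgroup of $\Gamma_1$, and thus acts freely on the universal cover $\widetilde X\simeq X'$. By the first case, $\rk G_2\le k-a$. Using Lemma \ref{lem:lattice} again, we obtain
\[
r\le\rk(G/G_1)+\dim(A/p)^G+\rk G_2\le a+(k-a)=k.\qedhere
\]
\end{proof}

\begin{remark}
For the standard action of $(\z/p)^k$ on $\prod S^{2m_i-1}$, the matrix of $\St$ on $V$ is diagonal and
\[
f(g)=\prod_{i=1}^k m_i\,(1-g_i^{\,p-1}).
\]
So the degree estimate is exact, and $f$ carries no information if $p$ divides some $m_i$. Condition (2) has a different role. It makes $f$ computable on the $(2p-1)$-skeleton of $BG_0$, where $X$ has a base point and the exterior classes of $H^*(BG_0)$ cause no differentials. Without it we do not know how to bound the degree of such a polynomial by $k(p-1)$.
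\end{remark}

\begin{thebibliography}{99}
\bibitem{AB} A.~Adem and W.~Browder, \emph{The free rank of symmetry of $(S^n)^k$}, Invent. Math. \textbf{92} (1988), 431--440.
\bibitem{AD} A.~Adem and J.~F.~Davis, \emph{Topics in transformation groups}, Handbook of Geometric Topology, North-Holland, 2002; arXiv:math/9706228.
\bibitem{AH} C.~Allday and S.~Halperin, \emph{Lie group actions on spaces of finite rank}, Quart. J. Math. Oxford \textbf{29} (1978), 63--76.
\bibitem{Carlsson80} G.~Carlsson, \emph{On the non-existence of free actions of elementary abelian groups on products of spheres}, Amer. J. Math. \textbf{102} (1980), 1147--1157.
\bibitem{Carlsson} G.~Carlsson, \emph{On the rank of abelian groups acting freely on $(S^n)^k$}, Invent. Math. \textbf{69} (1982), 393--400.
\bibitem{Conner} P.~E.~Conner, \emph{On the action of a finite group on $S^n\times S^n$}, Ann. of Math. \textbf{66} (1957), 586--588.
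\bibitem{Hanke} B.~Hanke, \emph{The stable free rank of symmetry of products of spheres}, Invent. Math. \textbf{178} (2009), 265--298.
\bibitem{Heller} A.~Heller, \emph{A note on spaces with operators}, Illinois J. Math. \textbf{3} (1959), 98--100.
\bibitem{Lewis} G.~Lewis, \emph{Free actions on $S^n\times S^n$}, Trans. Amer. Math. Soc. \textbf{132} (1968), 531--540.
\bibitem{Lurie} J.~Lurie, \emph{Higher Algebra}, 2017.
\bibitem{OY} O.~B.~Okutan and E.~Yal\c{c}\i n, \emph{Free actions on products of spheres at high dimensions}, Algebr. Geom. Topol. \textbf{13} (2013), 2087--2099.
\bibitem{Su} Y.~Su, \emph{Free involutions on $S^2\times S^3$}, arXiv:0907.2800.
\bibitem{VdB} K.~VandeBogert, \emph{Carlsson's conjecture and the generalized total rank conjecture in characteristic two}, arXiv:2607.22844.
\end{thebibliography}

\end{document}
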